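\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ara}{\operatorname{ara}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Theorem}

\title{On the arithmetic rank of ideals of\\ cohomological dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I$ be an ideal of a noetherian ring $R$. We prove that if $H^l_I(R)=0$ for all $l\geq 2$, then two elements generate $I$ up to radical, whatever the dimension and the characteristic of $R$. In fact, every affine open subscheme of an affine scheme is the union of two principal open subsets. The number two is optimal. For an arbitrary ideal we show that the scheme $\Spec R\setminus V(I)$ determines the arithmetic rank up to one, and that the number of affine pieces needed to cover it determines the arithmetic rank up to a factor of two. Applications concern Matlis duals of local cohomology modules and zero loci of sections of positive vector bundles.
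\end{abstract}

\section{Introduction}

Rings are commutative and have a unit. For an ideal $I$ of a ring $R$ we write $H^l_I$ for local cohomology and $U_I$ for the open subscheme $\Spec R\setminus V(I)$. The arithmetic rank $\ara(I)$ is the least number of elements which generate an ideal with the same radical as $I$. Over a local ring, $D(-)$ is the Matlis dual.

Let $R$ be noetherian. The \v Cech complex shows that $H^l_I(R)=0$ for $l>\ara(I)$, and one would like to argue in the opposite direction, from vanishing to equations. Hellus \cite[Cor.~1.1.4]{Hel} found what has to be added to the vanishing over a local ring. If $H^l_I(R)=0$ for $l>h$ and $\underline x=x_1,\dots,x_h\in I$ is $R$-regular, then
\begin{equation}\label{hellus}
\sqrt I=\sqrt{\underline xR}\iff \underline x\text{ is regular on }D(H^h_I(R)).
\end{equation}
Hellus and St\"uckrad \cite[Thm.~3.7]{HS} gave further equivalent conditions. When no such sequence exists, these criteria give no upper bound for $\ara(I)$. This happens already for $h=1$, where the vanishing means that $U_I$ is affine (see \cite{Bre} for this condition).

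The upper bounds known to us in that case are the general ones, and they grow with the dimension. They are Kronecker's bound $\dim R+1$, and the bound $\dim R$ for local rings and for polynomial rings \cite{EE,Sto}. Results which reach the height, from \cite{CN} to the recent \cite{MZ}, depend on $\dim R/I$ being small or on $I$ having a special form. In section 2 we obtain a bound from the vanishing alone:

\begin{maintheorem}
For an ideal $I$ of a noetherian ring $R$ the following conditions are equivalent:

(i) $H^l_I(R)=0$ for all $l\geq 2$.

(ii) $U_I$ is affine.

(iii) There are $f,g\in I$ and $s\geq 0$ such that
\[
\sqrt I=\sqrt{(f,g)R}\qquad\text{and}\qquad (fg)^s\in(f^{s+1},g^{s+1})R .
\]
In particular, (i) implies $\ara(I)\leq 2$.
\end{maintheorem}

The equivalence of (i) and (ii) is Serre's criterion. What is new is the existence of $f$ and $g$. It is a special case of Theorem \ref{intrinsic}, which holds for every finitely generated ideal of every ring and shows that the abstract scheme $U_I$ determines $\ara(I)$ up to one. Corollary \ref{pieces} compares $\ara(I)$ with the number of affine pieces needed to cover $U_I$. This number is a variant of the affine stratification number of Roth and Vakil \cite{RV}.

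In section 3 we return to \eqref{hellus}. We show that a regular sequence of length $h-1$ on the Matlis dual can always be completed to $h+1$ equations. For $h=1$ the Matlis dual therefore determines $\ara(I)$ exactly. We also show that the zero locus of a section of a sufficiently positive vector bundle of rank $h$, on a projective variety of any dimension, is defined by $h+1$ elements of the section ring.

The theorem is sharp in three respects. One element does not suffice. In a graded ring, the number of \emph{homogeneous} equations can be arbitrarily large under hypothesis (i). Finally, in positive characteristic the vanishing of $H^l_I(R)$ for $l\geq3$ gives no bound on $\ara(I)$ at all (Remarks \ref{sharp} and \ref{height2}). Our method always spends one extra equation, so it does not decide whether curves in $\PP^3$ are set-theoretic complete intersections.

The proof uses two operations: adding a multiple of one equation to another, and raising an equation to a power. Both are classical in this subject, see \cite{EE,SV,Sto}. The additional idea is to carry them out among functions with poles along $V(I)$, and to keep track of an error term which vanishes there to high order.

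\section{Affine Complements}

\begin{definition}
(i) Let $A\subseteq B$ be rings and $\fa$ an ideal of $A$. The extension is called $\fa$-torsion if for every $b\in B$ there is $n$ with $\fa^nb\subseteq A$.

(ii) Let $U$ be a scheme. For $t\in\Gamma(U,\OO_U)$ let $U_t$ be the open set where $t$ does not vanish. We denote by $a(U)$ the least $n$ for which there are $t_1,\dots,t_n\in\Gamma(U,\OO_U)$ such that the $U_{t_i}$ are affine and cover $U$.

(iii) We denote by $p(U)$ the least number of affine locally closed subschemes whose union is the set $U$.
\end{definition}

If $U$ is affine, the function $t_1=1$ shows that $a(U)\leq1$.

Everything rests on the next lemma. We shall apply it only with $e=0$, but the induction needs the perturbation $e$. Powers of $\fa$ are taken in $A$.

\begin{lemma}\label{key}
Let $\fa=(x_1,\dots,x_r)A$, and let $A\subseteq B$ be an $\fa$-torsion extension. Let $0\leq j\leq r$ and $t\in(x_1,\dots,x_j)B$. Then there is an integer $n\geq1$ with the following property: for all $e\in\fa^n$ and all $v\in\fa$ there are $f,g\in\fa$ such that
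\[
\sqrt{(f,g)B}=\sqrt{(t+e,\,v)B}.
\]
\end{lemma}

\begin{proof}
We use induction on $j$. If $j=0$, then $t=0$, and we take $n=1$, $f=e$, $g=v$.

Let $j>0$. Put $x=x_j$ and $\fb=(x_1,\dots,x_{j-1})B$. Choose $b\in B$ with $t\equiv bx \pmod{\fb}$. Choose $N\geq1$ with $x^{N-1}t\in A$, so that $x^Nt\in\fa$. Then
\[
t':=t^{N+1}-b^Nx^Nt=t\,\bigl(t^N-(bx)^N\bigr)\in\fb .
\]
Let $n'$ be the integer which the induction hypothesis provides for $t'$. The $A$-module
\[
M=A+At+\dots+At^N+Ab^N\subseteq B
\]
is finitely generated, so $\fa^kM\subseteq A$ for some $k$. We claim that $n=n'+k$ has the required property. All choices so far depend only on $t$.

Let $e\in\fa^n$ and $v\in\fa$ be given. Define
\[
u=t+e,\qquad w=v^n+x^Nu,\qquad u'=u^{N+1}-b^Nw .
\]
We have $(u,v^n)B=(u,w)B$ and $(u^{N+1},w)B=(u',w)B$. Hence
\begin{equation}\label{radical}
\sqrt{(u,v)B}=\sqrt{(u',w)B}.
\end{equation}
Moreover $w=v^n+x^Nt+x^Ne$ belongs to $\fa$. The element $e':=u'-t'$ is
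\[
e'=\sum_{i=1}^{N+1}\binom{N+1}{i}e^it^{N+1-i}-b^N(v^n+x^Ne),
\]
so it lies in $\fa^nM=\fa^{n'}(\fa^kM)\subseteq\fa^{n'}$. The induction hypothesis, applied to $t'$, $e'$ and $w$, yields $f,g\in\fa$ with
\[
\sqrt{(f,g)B}=\sqrt{(t'+e',w)B}=\sqrt{(u',w)B}.
\]
By \eqref{radical} these elements are as required.
\end{proof}

\begin{theorem}\label{intrinsic}
Let $I$ be a finitely generated ideal of an arbitrary ring $R$. Then
\[
a(U_I)\leq\ara(I)\leq a(U_I)+1,
\]
and there are $a(U_I)+1$ elements of $I$ which generate $I$ up to radical.
\end{theorem}

\begin{proof}
Put $U=U_I$. If $f_1,\dots,f_n$ generate $I$ up to radical, then the sets $U_{f_i}=\Spec R_{f_i}$ are affine and cover $U$. This proves the first inequality.

Let $B=\Gamma(U,\OO_U)$. Let $A$ and $\fa$ be the images of $R$ and $I$ in $B$, and let $x_1,\dots,x_r$ generate $I$. The scheme $U$ is quasi-compact and separated, so
\begin{equation}\label{localize}
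\Gamma(U_t,\OO_U)=B_t\qquad\text{for every }t\in B
\end{equation}
(see \cite[Lemma II.5.14]{Har}). For $t=x_i$ this says $B_{x_i}=R_{x_i}$. Hence every $b\in B$ is multiplied into $A$ by a power of $x_i$, for each $i$. It follows that $A\subseteq B$ is $\fa$-torsion.

Let $n=a(U)$, and choose $t_1,\dots,t_n\in B$ such that the $U_{t_i}$ are affine and cover $U$. The functions $x_1,\dots,x_r$ have no common zero on the affine scheme $U_{t_i}$. By \eqref{localize} they generate the unit ideal of $B_{t_i}$. After replacing $t_i$ by a power, we may therefore assume that $t_i\in\fa B$.

Put $v_0=0$. For $i=1,\dots,n$ in turn, apply Lemma \ref{key} with $j=r$, $t=t_i$, $e=0$ and $v=v_{i-1}$. We obtain $f_i,v_i\in\fa$ such that
\[
\sqrt{(f_i,v_i)B}=\sqrt{(t_i,v_{i-1})B}.
\]
By induction on $i$, the ideals $(f_1,\dots,f_i,v_i)B$ and $(t_1,\dots,t_i)B$ have the same radical. The functions vanishing at a given point of $U$ form a prime ideal of $B$, and this prime does not contain all the $t_i$. Thus $f_1,\dots,f_n,v_n$ have no common zero on $U$. Lift them to elements of $I$. The common zero set of the lifts in $\Spec R$ is exactly $V(I)$.
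\end{proof}

\begin{theorem}\label{main}
Let $I$ be a finitely generated ideal of a ring $R$. Conditions (ii) and (iii) of the theorem in the introduction are equivalent. If $R$ is noetherian, they are also equivalent to (i).
\end{theorem}

\begin{proof}
(ii) $\Rightarrow$ (iii): We have $a(U_I)\leq 1$, so Theorem \ref{intrinsic} gives $f,g\in I$ with $\sqrt I=\sqrt{(f,g)R}$. Since $U_I$ is affine, $H^1(U_I,\OO)=0$. We compute this group from the cover by $\Spec R_f$ and $\Spec R_g$, and find that $1/(fg)\in R_{fg}$ is the sum of an element from $R_f$ and an element from $R_g$. Clearing denominators gives $(fg)^s\in(f^{s+1},g^{s+1})R$ for large $s$.

(iii) $\Rightarrow$ (ii): Write $(fg)^s=\alpha f^{s+1}+\beta g^{s+1}$. Then
\[
y=\frac{\alpha}{g^s}=\frac{f^s-\beta g}{f^{s+1}},\qquad
z=\frac{\beta}{f^s}=\frac{g^s-\alpha f}{g^{s+1}}
\]
are regular functions on $U_I$, and $yf+zg=1$. The open sets $(U_I)_f$ and $(U_I)_g$ are affine, so $U_I$ is affine by \cite[Exercise II.2.17]{Har}.

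(i) $\iff$ (ii) for noetherian $R$: For $l\geq2$ and every module $M$ we have $H^l_I(M)=H^{l-1}(U_I,\widetilde M)$. This shows (ii) $\Rightarrow$ (i). Conversely, assume (i). The functor $H^l_I$ commutes with direct sums and is zero for large $l$. Writing a module as a quotient of a free module and using descending induction on $l$, we get $H^l_I=0$ for all $l\geq2$. Every quasi-coherent sheaf on $U_I$ is the restriction of some $\widetilde M$. Thus $U_I$ is affine by Serre's criterion \cite[Thm.~III.3.7]{Har}.
\end{proof}

\begin{corollary}\label{twogen}
Let $R$ be any ring and $U\subseteq\Spec R$ an affine open subscheme. Then $U$ is the union of two principal open subsets of $\Spec R$, and the $R$-algebra $\Gamma(U,\OO_U)$ is generated by two elements.
\end{corollary}

\begin{proof}
As $U$ is quasi-compact, $U=U_I$ for a finitely generated ideal $I$. Take $f,g,y,z$ as in the preceding proof. The first statement is then clear. Let $C$ be the $R$-subalgebra of $B=\Gamma(U,\OO_U)$ generated by $y$ and $z$. Each element of the $C$-module $B/C$ is killed by a power of $(f,g)$, and $(f,g)C=C$. Hence $B=C$.
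\end{proof}

The theorem can be applied to one piece of $U_I$ at a time. This gives bounds for ideals of any height.

\begin{corollary}\label{pieces}
Let $I$ be an ideal of a noetherian ring $R$.

(i) If $J\subseteq I$ is an ideal such that $\Spec(R/J)\setminus V(I)$ is affine, then $\ara(I)\leq\ara(J)+2$.

(ii) One has $p(U_I)\leq\ara(I)\leq 2\,p(U_I)$.
\end{corollary}

\begin{proof}
(i) Theorem \ref{main}, applied to $R/J$, gives $f,g\in I$ with $\sqrt I=\sqrt{J+(f,g)R}$.

(ii) The first inequality follows from $p(U_I)\leq a(U_I)$. Let $Z\subseteq U_I$ be an affine locally closed subscheme. There are ideals $\fb,\fc$ with $Z=\Spec(R/\fb)\setminus V(\fc)$. Since $Z$ does not meet $V(I)$, we may replace $\fc$ by $\fc I$. Theorem \ref{main}, applied to $R/\fb$, gives two elements of $\fc I\subseteq I$ without a common zero on $Z$. Doing this for each of $p(U_I)$ pieces, we obtain $2\,p(U_I)$ elements of $I$ without a common zero on $U_I$.
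\end{proof}

\section{Arithmetic Rank and Matlis Duals}

In the first three statements of this section, $R$ is a noetherian local ring and $I$ is a proper ideal such that $H^l_I(R)=0$ for all $l\neq h$, where $h\geq1$. Then $I$ has grade $h$, the module $H^h_I(R)$ is not zero, and $\ara(I)\geq h$. We put
\[
D_I:=D(H^h_I(R)).
\]
The following lemma is the usual way of proving \eqref{hellus}. We need it for shorter sequences.

\begin{lemma}\label{regular}
Let $x_1,\dots,x_i\in I$ be an $R$-regular sequence and $R_i=R/(x_1,\dots,x_i)R$. The sequence is $D_I$-regular if and only if $H^l_I(R_i)=0$ for all $l>h-i$. In this case $H^l_I(R_i)=0$ for all $l\neq h-i$, and
\[
D(H^{h-i}_I(R_i))\cong D_I/(x_1,\dots,x_i)D_I .
\]
\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being trivial. Consider the long exact sequence belonging to
\[
0\to R_{i-1}\xrightarrow{x_i}R_{i-1}\to R_i\to0 .
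\]
Each of the two conditions implies the corresponding condition for $i-1$. This is clear for regularity. If $H^l_I(R_i)=0$ for $l>h-i$, then $x_i$ acts injectively on $H^l_I(R_{i-1})$ for $l>h-i+1$. These modules are $I$-torsion, so they vanish.

We may therefore assume all the assertions for $i-1$. Put $H'=H^{h-i+1}_I(R_{i-1})$, so that $D(H')\cong D_I/(x_1,\dots,x_{i-1})D_I\neq0$. There is an exact sequence
\[
0\to H^{h-i}_I(R_i)\to H'\xrightarrow{x_i}H'\to H^{h-i+1}_I(R_i)\to0,
\]
and the remaining modules $H^l_I(R_i)$ vanish. Apply the exact faithful functor $D$. We see that $x_i$ is injective on $D(H')$ if and only if $H^{h-i+1}_I(R_i)=0$, and that
\[
D(H')/x_iD(H')\cong D(H^{h-i}_I(R_i)).
\]
This quotient is not zero, because $x_i$ has a nonzero kernel on the nonzero $I$-torsion module $H'$.
\end{proof}

\begin{theorem}\label{matlis}
Let $\underline x=x_1,\dots,x_{h-1}\in I$ be an $R$-regular sequence. The following conditions are equivalent:

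(i) $\underline x$ is $D_I$-regular.

(ii) $H^l_I(R/\underline xR)=0$ for all $l\geq2$.

(iii) $\Spec(R/\underline xR)\setminus V(I)$ is affine.

(iv) There are $f,g\in I$ and $s\geq0$ such that $\sqrt I=\sqrt{(\underline x,f,g)R}$ and $(fg)^s\in(\underline x,f^{s+1},g^{s+1})R$.
\end{theorem}

\begin{proof}
The equivalence of (i) and (ii) is Lemma \ref{regular} with $i=h-1$. The equivalence of (ii), (iii) and (iv) is Theorem \ref{main} for the ring $R/\underline xR$.
\end{proof}

\begin{corollary}\label{depth}
Let $\delta$ be the greatest length of a sequence in $I$ which is regular on both $R$ and $D_I$. If $\delta\geq h-1$, then
\[
\ara(I)=2h-\delta .
\]
In particular, $\ara(I)=2-\delta$ always holds when $h=1$.
\end{corollary}

\begin{proof}
Since $I$ has grade $h$, we have $\delta\leq h$. If $\delta=h$, then $\ara(I)=h$ by \eqref{hellus}. Conversely, suppose that $h$ elements of $I$ generate $I$ up to radical. They generate an ideal of grade $h$ in a local ring, so they form an $R$-regular sequence. By \eqref{hellus} this sequence is $D_I$-regular, and $\delta=h$. Thus $\delta=h-1$ forces $\ara(I)\geq h+1$, while Theorem \ref{matlis} gives $\ara(I)\leq h+1$.
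\end{proof}

We now give a class of ideals of arbitrary height for which $h-1$ equations with affine complement can be constructed. From here on, $k$ is an algebraically closed field. The next lemma is essentially \cite[Lemma 3.1]{KV}; we include the argument.

\begin{lemma}\label{finite}
Let $P\subseteq\PP^M_k$ be a closed subscheme, and let $\pi:P\to V$ be a morphism to a projective variety whose fibres have dimension at most $e$. Then there are $e$ forms of positive degree whose zero scheme in $P$ is finite over $V$.
\end{lemma}

\begin{proof}
A projective morphism with finite fibres is finite. So it suffices to show that, for $e\geq1$, one form lowers the bound on the fibre dimension to $e-1$.

Let $F$ be the vector space of forms of some degree $d>\dim V$. By semicontinuity of fibre dimension, the set
\[
\Sigma=\{(v,g)\in V\times F\mid \dim(\pi^{-1}(v)\cap V(g))\geq e\}
\]
is closed. If $(v,g)$ is a closed point of $\Sigma$, then $g$ vanishes on one of the finitely many $e$-dimensional components of $\pi^{-1}(v)$. Such a component contains $d+1$ distinct points, and they impose independent conditions on $F$. Hence
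\[
\dim\Sigma\leq\dim V+\dim F-(d+1)<\dim F ,
\]
and some $g\in F$ is not in the image of $\Sigma$.
\end{proof}

\begin{theorem}\label{bundle}
Let $V$ be an integral projective variety of positive dimension over $k$. Let $\OO(1)$ be an ample line bundle on $V$, and put $R=\bigoplus_{j\geq0}H^0(V,\OO(j))$. Let $E$ be a vector bundle of rank $h\geq1$ on $V$. There is an integer $m_0$ such that, for every $m\geq m_0$ and every $\sigma\in H^0(V,E(m))$,
\[
\ara(I)\leq h+1 .
\]
Here $I\subseteq R$ is generated by the homogeneous elements of positive degree which vanish on the zero locus $Z$ of $\sigma$.
\end{theorem}

\begin{proof}
Let $\pi:P\to V$ be the bundle of lines in $E$, with tautological subbundle $L=\OO_P(-1)\subseteq\pi^*E$. Embed $P$ by a very ample line bundle $\OO_P(a)\otimes\pi^*\OO(b)$ with $a,b\geq1$. Lemma \ref{finite} gives sections
\[
g_i\in H^0\bigl(V,\Sym^{ad_i}(E^*)(bd_i)\bigr),\qquad d_i\geq 1,\quad i=1,\dots,h-1,
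\]
whose zero scheme $W\subseteq P$ is finite over $V$. Then $\pi^*\OO(1)$ is ample on $W$. Choose $m_0\geq0$ such that $L(m):=L\otimes\pi^*\OO(m)$ is ample on $W$ for all $m\geq m_0$.

Let $m\geq m_0$ and let $\sigma$ be given. Evaluating $g_i$ on $\sigma$ gives a homogeneous element $x_i=g_i(\sigma)\in I$ of degree $d_i(am+b)$. Let $Y\subseteq V\setminus Z$ be the zero scheme of $x_1,\dots,x_{h-1}$. We claim that $Y$ is affine.

Let $W'\subseteq W$ be the closed subscheme where the image of $\pi^*\sigma$ in $(\pi^*E/L)(m)$ vanishes. On $W'$, the section $\pi^*\sigma$ is a section of the ample line bundle $L(m)$. Its nonvanishing locus $W'_\sigma$ is therefore affine. Now $v\mapsto[\sigma(v)]$ is a section of $\pi$ over $V\setminus Z$. It identifies $V\setminus Z$ with the subscheme of $P$ where $\pi^*\sigma$ is a nonzero element of $L(m)$, and under this identification $g_i$ becomes $x_i$. Hence $Y\cong W'_\sigma$, which proves the claim.

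The projection $\Spec R\setminus V(R_+)\to V$ is an affine morphism. The preimage of $Y$ is $\Spec(R/(x_1,\dots,x_{h-1})R)\setminus V(I)$, so this scheme is affine too. Corollary \ref{pieces}\,(i) gives $\ara(I)\leq(h-1)+2$.
\end{proof}

\begin{remark}\label{sharp}
For every $n\geq1$ there are a normal graded $k$-algebra $R$ and a homogeneous prime $I$ of height one with the following properties: $U_I$ is affine, $\ara(I)=2$, and at least $n+1$ homogeneous elements are needed to generate $I$ up to radical.
\end{remark}

\begin{proof}
Let $R$ be the section ring of $\OO(2,1)$ on $V=\PP^n\times\PP^n$. Let $I$ be the ideal of the divisor $Z=\{\sum y_iz_i=0\}$. This divisor is ample, so $V\setminus Z$ and $U_I$ are affine. Hence $\ara(I)\leq2$. The divisor class group of $R$ is $\Z^2/\Z(2,1)$, and the class $(1,1)$ of $I$ has infinite order in it. Thus $\ara(I)\neq1$.

The first projection makes $V\setminus Z$ a bundle of affine spaces over $\PP^n$. Its Chow ring is therefore $\Z[\eta]/(\eta^{n+1})$, where $\eta=c_1(\OO(1,0))$. As $\OO(1,1)$ is trivial on $V\setminus Z$, we have $c_1(\OO(2,1))=\eta$ there. Suppose that $m$ homogeneous elements, of degrees $d_1,\dots,d_m\geq1$, generate $I$ up to radical. They form a nowhere vanishing section of $\bigoplus_i\OO(2,1)^{\otimes d_i}$ on $V\setminus Z$. The top Chern class $d_1\cdots d_m\,\eta^m$ of this bundle must vanish, so $m\geq n+1$.
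\end{proof}

\begin{remark}\label{height2}
If $k$ has positive characteristic, there are ideals $I$ in polynomial rings $R$ over $k$ with $H^l_I(R)=0$ for all $l\neq2$ and with $\ara(I)$ arbitrarily large.
\end{remark}

\begin{proof}
This combines two known results. Let $I$ be generated by the maximal minors of a generic $t\times(t+1)$ matrix. Then $I$ has height two and $R/I$ is Cohen--Macaulay. In a regular ring of positive characteristic this implies $H^l_I(R)=0$ for $l\neq2$ \cite[Prop.~III.4.1]{PS}. On the other hand, the ideal of $t$-minors of a generic $m\times n$ matrix has arithmetic rank $mn-t^2+1$ \cite{BS}. In our case this number is $t+1$.
\end{proof}

In positive characteristic, then, cohomological dimension at most $h$ bounds the arithmetic rank exactly when $h\leq1$. We have not settled the following two points.

\begin{question}
For noetherian rings containing $\mathbb Q$ and $h\geq2$, is $\ara(I)$ bounded in terms of $h$ when $H^l_I(R)=0$ for all $l>h$? Can $2\,p(U_I)$ be replaced by $p(U_I)+1$ in Corollary \ref{pieces}?
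\end{question}

\end{document}
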